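\documentclass[pra,onecolumn,amsmath,amssymb,nofootinbib]{revtex4}

\begin{document}

\title{The ferromagnetic phase of the three-dimensional gauge-glass model\\
away from the Nishimori line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the cubic-lattice XY model with quenched random phase shifts is ferromagnetic in a two-dimensional region of its temperature-disorder ($T$-$\sigma$) plane, namely for $T\le T_0$ and $\sigma\ln(1/T)\le c_0$, where $T_0$ and $c_0$ are positive constants. The result covers both the cosine and the Gaussian distribution of the shifts. Earlier proofs of long-range order with random shifts were confined to the Nishimori line $T=\sigma$.

We also determine the leading behavior of the order parameters. As $T$ and $\sigma\ln(1/T)$ tend to zero, the large-distance magnetic and overlap correlations behave as $1-g_0(T+\sigma)$ and $1-2g_0T$, with $g_0=0.2527\ldots$. On the Nishimori line this replaces the known bound $O(\sqrt{T\ln(1/T)})$ on the deviation from saturation by its exact leading term. The proof absorbs vortex loops and other defects, scale by scale, into a uniformly convex spin-wave Hamiltonian.
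\end{abstract}

\maketitle

\section{Introduction and summary}
\label{intro}

The XY model with random phase shifts, or gauge glass, is among the simplest systems in which quenched frustration competes with the breaking of a continuous symmetry. Alba and Vicari~\cite{AV} mapped its three-dimensional (3D) phase diagram by Monte Carlo simulations. They found paramagnetic, ferromagnetic and glassy phases, which meet at $T_M=\sigma_M=0.7840(2)$ on the Nishimori (N) line. The stability of the ferromagnetic phase at weak disorder had been predicted from the roughness of a single vortex line~\cite{LNRS}. Gauge symmetry excludes ferromagnetism for $\sigma>\sigma_M$~\cite{ON}.

Much less has been proved about the existence of the ordered phase. For the pure model long-range order is classical~\cite{FSS,FS82,Bal}, and so is the validity of the spin-wave expansion~\cite{BFLLS}. Order also survives random dilution, which causes no frustration~\cite{DG}. With random shifts, Garban and Spencer~\cite{GS}, building on Abbe {\em et al.}~\cite{AMMSS}, proved that on the N line the magnetic correlation is at least $1-\sqrt{CT\ln(1/T)}$ at low $T$. They conjectured that the true deviation from one is of order $T$. Their argument uses the independence of the bond energies, which is special to $T=\sigma$. Order on that line does not by itself imply order at lower temperatures, as a recent example with Ising spins shows~\cite{Pei}. To our knowledge, ferromagnetism of the 3D gauge glass had not been proved at any point off the N line with $\sigma>0$.

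In this paper we prove it in a region which extends on both sides of the N line, and we compute the order parameters there to leading order.

We consider angles $\theta_x$ on the periodic lattice $(\mathbb Z/L\mathbb Z)^3$, $L\ge3$, with Gibbs weight $e^{-{\cal H}/T}$ and
\begin{equation}
{\cal H}=-\sum_{\langle xy\rangle}\cos(\theta_x-\theta_y-A_{xy}).
\end{equation}
The shifts are independent, with a common even density $P$ on the real line such that
\begin{equation}
P(t+h)\le P(t)\,e^{-h^2/(5\sigma)}\qquad\text{for all }t,h\ge0 .
\label{law}
\end{equation}
The Gaussian of variance $\sigma$ satisfies Eq.~(\ref{law}). So does the distribution $P(t)\propto e^{(\cos t)/\sigma}$ on $[-\pi,\pi]$ used in Refs.~\cite{AV,GS}, because $\cos t-\cos(t+h)\ge2\sin^2(h/2)\ge 2h^2/\pi^2$ when $t+h\le\pi$. Writing $\langle\cdot\rangle$ for the thermal average and $[\cdot]$ for the disorder average, the magnetic and overlap correlations are
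\begin{equation}
G(x-y)=[\langle e^{i(\theta_y-\theta_x)}\rangle],\qquad
G_o(x-y)=[\,|\langle e^{i(\theta_y-\theta_x)}\rangle|^2\,].
\end{equation}
The effective resistance between $x$ and $y$,
\begin{equation}
\Omega_{xy}=\frac{2}{L^3}\sum_{p\ne0}
\frac{1-\cos p\cdot(x-y)}{4\sum_i\sin^2(p_i/2)},
\end{equation}
is bounded uniformly in $L,x,y$. At large distance it tends to $2g_0$, where $g_0=0.2527\ldots$ is the Green function of the cubic lattice at the origin. Our main result is the following.

\medskip\noindent
{\bf Theorem.} {\em For every $\epsilon>0$ there are $T_0,c_0>0$ such that, if $P$ satisfies Eq.~(\ref{law}) and
\begin{equation}
0<T\le T_0,\qquad \sigma\ln(1/T)\le c_0,
\label{region}
\end{equation}
then for all $L$, $x$ and $y$}
\begin{align}
\left|G(x-y)-1+\tfrac12\left(T+[A^2]\right)\Omega_{xy}\right|&\le\epsilon\,(T+\sigma),
\label{mainG}\\
\left|G_o(x-y)-1+T\,\Omega_{xy}\right|&\le\epsilon\, T .
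\label{mainGo}
\end{align}

Here $[A^2]$ is the variance of one shift. It is $O(\sigma)$ in general, and $\sigma+o(\sigma)$ for the cosine and Gaussian distributions. Thus, for small fixed $\sigma$, there is ferromagnetic order on the whole interval $e^{-c_0/\sigma}\le T\le T_0$. The theorem does not cover the limit $T\to0$ at fixed $\sigma$. Its constants are not numerically useful, and it makes no statement about the glassy phase or the critical exponents.

The proof starts from a convex spin-wave Hamiltonian coupled to defects with positive weights. If the spin waves are integrated out in a large ball around an isolated cluster of defects, its weight becomes almost insensitive to the remaining spin waves. It can then be absorbed into the Hamiltonian without spoiling convexity, {\em even if the disorder makes that weight large}. We repeat this at all scales. The configurations which are never absorbed are so dense that their entropy is $O(\ln(1/T))$ per defect, while a fractional moment of their weight is exponentially small in $\min(1/T,1/\sigma)$ per defect.

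Several ingredients come from earlier work. Convexity was recovered by partial integration, for gradient models without disorder or vortices, in Refs.~\cite{CDM,AKM}. Convex gradient models with disorder were treated by variance inequalities in Ref.~\cite{CK}. The counting of hierarchically dense sets is in the spirit of Refs.~\cite{FS81,Gacs}.

Sec.~\ref{notations} fixes the notation. In Sec.~\ref{convex} we derive the properties of nearly quadratic Hamiltonians which we need. Sec.~\ref{multi} constructs the multiscale representation, and Sec.~\ref{weight} bounds the weight of the surviving defects. In Sec.~\ref{ferro} we average over the disorder and complete the proof.

\section{Notations}
\label{notations}

We set $\beta=1/T$ and fix $x$, $y$ and a number $0<\varepsilon\le1/100$. Positive constants $C,c$ depend at most on $\varepsilon$, and constants implied by $O(\cdot)$ are absolute. We always take $\beta$ large enough in terms of $\varepsilon$ alone.

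Distances are measured in the maximum norm, and $B(z,r)$ is the ball of center $z$ and radius $r$. Bonds and plaquettes are located at their lowest corner. A {\em form} is a real function on the positively oriented bonds, and $d$ is the lattice exterior derivative. We write $\|u\|$ for the Euclidean norm and $\|u\|_X$ for its restriction to the bonds located in $X$. A function of a form {\em depends on $X$} if it involves only these bonds. A form $u$ is {\em exact on $X$} if it equals a gradient $d\psi$ on these bonds. For a ball which does not wind around the lattice, this holds whenever $du=0$ on the plaquettes located in it.

For a smooth positive function $h$ of a form $\eta$, let $N(h)$ be the smallest number such that
\begin{equation}
|\partial_v^nh(\eta)|\le N(h)^n\,h(\eta)\qquad
\text{for all }\eta,\quad\|v\|=1,\quad n=1,2,3,
\end{equation}
and put $N(0)=0$. The Leibniz rule gives
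\begin{equation}
N(h+h')\le\max\{N(h),N(h')\},\qquad N(hh')\le N(h)+N(h'),\qquad N(1/h)\le3N(h),
\label{Nrules}
\end{equation}
and $|\partial_v^n\ln h|\le(2N(h))^n$.

We use the parameters and length scales
\begin{equation}
\Lambda_k=\beta^{(k+2)^2},\quad \tau_k=\Lambda_{k+1}^{-9},\qquad
r_0=1,\quad
\frac{\rho_k}{r_k}=\frac{R_k}{\rho_k}=\frac{r_{k+1}}{R_k}=\Lambda_{k+1}^{11/\alpha},
\label{scales}
\end{equation}
where $\alpha\in(0,1]$ is the absolute constant of Eq.~(\ref{decay}) below. Note that $\ln r_k\le Ck^3\ln\beta$, and that $\Lambda_{k+1}/\Lambda_k=\beta^{2k+5}$ exceeds $C8^k$. Let $k_*\ge0$ be the first integer with $10\,r_{k_*+1}>L$. Only levels $k\le k_*$ occur.

\section{The nearly quadratic Hamiltonians}
\label{convex}

\subsection{Convexity and linear response}

A {\em Hamiltonian of level $k$} is a smooth function of an arbitrary form $\eta$,
\begin{equation}
H(\eta)=\sum_eV(\eta_e)-\sum_{j<k}\ \sum_{W\in{\cal W}_j}W(\eta),
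\label{Hk}
\end{equation}
with the following properties. The potential $V$ is even, $|V''/\beta-1|\le\varepsilon$ and $|V'''|\le C\beta$. Each $W\in{\cal W}_j$ is even and nonnegative, and depends on a ball $X_W$ of diameter at most $r_{j+1}$. For each $j$, a site lies in at most $C$ of these balls. Finally,
\begin{equation}
N(e^W)\le\Lambda_{j+1},\qquad
|\partial_uW|\le\tau_j\|u\|_{X_W}\quad\text{for $u$ exact on $X_W$}.
\label{Wprop}
\end{equation}
Deleting some of the terms $W$ preserves these properties.

Apply the inequality $\sup|f'|^2\le4\sup|f|\sup|f''|$ to $f(t)=\partial_uW(\eta+tv)$. For $u$ exact on $X_W$ and {\em arbitrary} $v$ it gives
\begin{equation}
|\partial_v\partial_uW|\le C\Lambda_{j+1}^{-3}\|u\|_{X_W}\|v\|_{X_W}.
\end{equation}
Write ${\rm Hess}\,H=\beta(1+M)$, with $M=M(\eta)$ symmetric. Summing over the terms,
\begin{equation}
\|Mu\|\le2\varepsilon\|u\|\qquad\text{if $u$ is exact on every $X_W$}.
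\label{Mbound}
\end{equation}
The families ${\cal W}_i$ with $i\ge j$ contribute at most $\Lambda_{j+1}^{-3}\|u\|$ to this bound. The bound is also local: $\|Mu\|_X$ involves $u$ only on $X$ and on the balls $X_W$ which meet $X$. For arbitrary unit $v$ we have $|\partial_v^nH|\le C\Lambda_k^n$ for $n=2,3$.

Let $Q$ be a ball or the whole lattice. Let ${\cal E}$ be the space of gradients $d\psi$ with $\psi=0$ outside $Q$, and $\Pi$ the orthogonal projection on ${\cal E}$. We denote by $\mu=\mu_\eta$ the probability measure proportional to $e^{-H}$ on $\eta+{\cal E}$, and set
\begin{equation}
{\cal F}(\eta)=-\ln\int_{\cal E}e^{-H(\eta+\zeta)}\,d\zeta .
\end{equation}
By Eq.~(\ref{Mbound}) and symmetry, $\|\Pi M\|\le2\varepsilon$. In particular $\mu$ is log-concave with curvature at least $0.98\beta$. We use two standard facts about such measures. First~\cite{Led}, if $F$ has Lipschitz constant $\ell$ along ${\cal E}$, then
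\begin{equation}
\mu(e^{F-\mu(F)})\le e^{\ell^2/\beta},\qquad{\rm Var}_\mu F\le2\ell^2/\beta .
\label{herbst}
\end{equation}
Second, let ${\cal L}=\beta^{-1}(\Delta_{\cal E}-\Pi\nabla H\cdot\nabla)$ be the Langevin generator of $\mu$. The Helffer-Sj\"ostrand formula~\cite{HS} states that
\begin{equation}
{\rm Cov}_\mu(F,F')=\beta^{-1}\mu(\nabla F\cdot\zeta),\qquad
(1-{\cal L}+\Pi M)\zeta=\Pi\nabla F',
\label{HS}
\end{equation}
where the function $\zeta$ takes values in ${\cal E}$.

The resolvent ${\cal S}=(1-{\cal L})^{-1}$ is a Markov operator which preserves $\mu$. It acts separately on each component of a form-valued function, and it is a contraction in every $L^p(\mu)$. Hence, for a fixed form $u$ and a bounded form-valued function $f$, the equation
\begin{equation}
\xi=(1-\Pi)u-{\cal S}\,\Pi(M\xi+f)
\label{xi}
\end{equation}
has a unique bounded solution. It takes values in $u+{\cal E}$, and
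\begin{equation}
\sup\|\xi\|\le(\|u\|+\sup\|f\|)/(1-2\varepsilon).
\label{xibound}
\end{equation}
Equation~(\ref{xi}) says that $\zeta=u-\xi$ solves $(1-{\cal L}+\Pi M)\zeta=\Pi((1+M)u+f)$. Derivatives with respect to the base point $\eta$ are given by $\partial_v\mu(F)=\mu(\partial_vF)-{\rm Cov}_\mu(F,\partial_vH)$. Applying Eq.~(\ref{HS}) to either argument of the covariance, we obtain
\begin{align}
\partial_u\,\mu(F)&=\mu(\nabla F\cdot\xi)&&\text{if }f=0,
\label{resp1}\\
\nabla\mu(\beta^{-1}\partial_uH+F)&=\mu\big((1+M)\xi+\nabla F\big)&&\text{if }\Pi f=\Pi\nabla F.
\label{resp2}
\end{align}

\subsection{Decay of the response}

Let $B(z,R)\subset Q$ with $R\le L/10$, and let $u$ be exact on $B(z,R)$. Fix $p=2$ or $p=\infty$. Denote by $n(\rho)$ and $n'(\rho)$ the $L^p(\mu)$ norms of $\|\xi\|_{B(z,\rho)}$ and $\|M\xi+f\|_{B(z,\rho)}$. Suppose that, for some $1\le r\le R$ and $s\ge0$, we have $n'(\rho)\le n(2\rho)/50+s$ whenever $r\le\rho\le R/2$. Then
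\begin{equation}
n(r)\le C(r/R)^\alpha\,n(R)+Cs ,
\label{decay}
\end{equation}
with an absolute exponent $\alpha\in(0,1]$.

This follows from a Campanato iteration~\cite{Gia}. Put $\xi'=\xi+{\cal S}\Pi\,1_{B(z,\rho)}(M\xi+f)$. The projection $\Pi$ preserves the divergence at the sites of $Q$. By Eq.~(\ref{xi}), $\xi'$ is therefore divergence free on $B(z,\rho-1)$. It is also exact on $B(z,\rho)$, so its three components are harmonic functions on $B(z,\rho-2)$. The mean-value inequality for lattice harmonic functions gives $\|\xi'\|_{B(z,\vartheta\rho)}\le O(\vartheta^{3/2})\|\xi'\|_{B(z,\rho)}$ for small $\vartheta$ with $\vartheta\rho\ge1$. Fix $\vartheta$ so that the prefactor is at most $1/4$. Then
\begin{equation}
n(\vartheta\rho)\le\tfrac14\big(n(\rho)+n'(\rho)\big)+n'(\rho)\le\tfrac12n(2\rho)+2s,
\end{equation}
and iteration gives Eq.~(\ref{decay}).

\subsection{Conditional averages of local weights}

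Let $H$ have level $k<k_*$, and take $Q=B(z,\rho_k)$ and $X=B(z,2\rho_k)$. If $F$ depends on $B(z,10r_k)$, then $\mu_\eta(F)$ depends on $X$. Let $u$ be exact on $X$ and zero elsewhere. The local form of Eq.~(\ref{Mbound}) allows us to use Eq.~(\ref{decay}) with $p=\infty$, $f=0$, $s=0$, $r=10r_k$ and $R=\rho_k$. With Eqs.~(\ref{scales}) and (\ref{resp1}) we get
\begin{equation}
|\partial_u\,\mu(F)|\le\Lambda_{k+1}^{-10}\,\|u\|_X\;\mu(\|\nabla F\|).
\label{smooth}
\end{equation}

Now let $h>0$ depend on $B(z,10r_k)$, with $N(h)\le\Lambda$ for some $\Lambda\ge\Lambda_k$. Then $K(\eta)=\mu_\eta(h)$ satisfies
\begin{equation}
N(K)\le C\Lambda,\qquad
|\partial_u\ln K|\le\Lambda\,\Lambda_{k+1}^{-10}\|u\|_X\quad\text{for $u$ exact on $X$}.
\label{Kprop}
\end{equation}
No bound on the size of $h$ is required.

The second inequality is Eq.~(\ref{smooth}). For the first, take $\|v\|=1$ and write
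\begin{equation}
K(\eta+tv)=\frac{\mu\big(h(\cdot+tv)\,e^{-E_t}\big)}{\mu(e^{-E_t})},\qquad
E_t=H(\cdot+tv)-H-t\,\mu(\partial_vH).
\end{equation}
The $n$th derivative of the numerator at $t=0$, $n\le3$, is at most $C\mu(h\,(\Lambda+|E'|)^n)$, where $E'=\partial_vH-\mu(\partial_vH)$. This function is $2\beta$-Lipschitz along ${\cal E}$. Equation~(\ref{herbst}) and Jensen's inequality give $\mu(h\,e^{\pm\Lambda E'/\beta})\le e^{9\Lambda^2/\beta}\mu(h)$. Since $\Lambda\ge\beta$, the event $|E'|>9\Lambda+t$ has probability at most $2e^{-t}$ under the measure $h\mu/\mu(h)$. The derivative is thus at most $C\Lambda^n\mu(h)$. The denominator is the case $h=1$, and Eq.~(\ref{Kprop}) follows.

\section{The multiscale representation}
\label{multi}

\subsection{Spin waves and defects}

We first construct a potential $V$ as in Eq.~(\ref{Hk}) and an even, positive, $2\pi$-periodic function $g$ such that
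\begin{equation}
e^{\beta(\cos t-1)}=(1+g(t))\sum_{m\in\mathbb Z}e^{-V(t+2\pi m)},\qquad
N(g)\le\beta^4,\qquad g(t)\le e^{-c_g\beta+\beta t^2/3},
\label{split}
\end{equation}
where $c_g>0$ depends only on $\varepsilon$.

Choose a small $\delta>0$ with $\cos2\delta\ge1-\varepsilon/2$. Let $0\le\chi\le1$ be a smooth even function, equal to one on $[-\delta,\delta]$ and to zero outside $[-2\delta,2\delta]$. Define $U$ by $U''=\chi\cos t+1-\chi$ and $U(0)=U'(0)=0$. Then $\max\{1-\cos t,\,0.49t^2\}\le U\le t^2/2$, and $U=1-\cos t$ on $[-\delta,\delta]$. Set
\begin{equation}
w_0(t)=\beta(\cos t-1)-\ln\sum_me^{-\beta U(t+2\pi m)},\qquad
w_1(t)=\frac{\beta^{-2}}{1+e^{\beta(\cos t-\cos\delta)}},
\end{equation}
and $V=\beta U+w_1$, $w=w_0+w_1$, $g=e^w-1$. The identity in Eq.~(\ref{split}) is immediate. Since $|w_1^{(n)}|\le C\beta^nw_1$ for $n\le3$, the potential $V$ has the required properties.

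It suffices to check the bounds on $g$ for $|t|\le\pi$. For $|t|\le2$ the terms $m\neq0$ are negligible: $w_0$ differs from $\beta(U-1+\cos t)\ge0$ by at most $e^{-5\beta}$, together with three derivatives. For $2\le|t|\le\pi$ we have $w_0\ge\beta/2$. Moreover $w_1\ge\beta^{-2}e^{-\beta}$ everywhere, and $w_1\ge\beta^{-2}/2$ for $|t|\ge\delta$. Hence $w\ge w_1/2>0$. We have $|w^{(n)}|\le C\beta^n$ everywhere and $|w^{(n)}|\le C\beta^nw_1$ for $|t|\le\delta$. Thus $|w^{(n)}|\le C\beta^{n+2}\min(w,1)$, which gives $N(g)\le C\beta^3$. For $|t|\le\delta/2$ we have $g\le2w_1\le e^{-c\beta}$. For $|t|\ge\delta/2$ we use $t^2/2-1+\cos t\le0.3\,t^2$, which gives $\ln g\le1+\beta t^2/3-\beta\delta^2/120$. This proves Eq.~(\ref{split}).

A {\em defect configuration} is a pair $D=(S,q)$, where $S$ is a set of bonds and $q$ is an integer function on plaquettes with $dq=0$. Its defects are the bonds of $S$ and the plaquettes with $q_p\ne0$. Its {\em mass} is $|D|=|S|+\sum_p|q_p|$, and $-D=(S,-q)$.

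Let $Z(O)$ be the unnormalized thermal integral of a bounded periodic function $O$ of $\theta_y-\theta_x$. Insert Eq.~(\ref{split}) on every bond, expand $\prod_e(1+g)$, and unfold the angles into a real field $\varphi$ with $\varphi_x=0$. Up to a constant factor, we obtain the case $k=0$ of
\begin{equation}
Z(O)=\sum_D\ \sum_{m:\,dm=q^\circ}\ \int d\varphi\;O(\varphi_y)\;
e^{-H_k(\eta)}\,h_k(D;\eta),\qquad \eta=d\varphi-A+2\pi m .
\label{rep}
\end{equation}
Here $m$ runs over integer forms modulo gradients of integer functions. For $k=0$ we have $q^\circ=q$, $H_0=\sum_eV(\eta_e)$ and $h_0(D;\eta)=\prod_{e\in S}g(\eta_e)$.

\subsection{The representation at level $k$}
\label{levelk}

Call $D$ {\em $k$-dense} if, for every $j\le k$ and every site $z$ carrying a defect, the ball $B(z,r_j)$ contains $x$, or $y$, or a mass at least $2^j$. We shall prove that for every $k\le k_*$ Eq.~(\ref{rep}) holds with a Hamiltonian $H_k$ of level $k$ and with weights $h_k$ having the three properties below. The disorder enters $H_k$ and $h_k$ only through their argument $\eta$.

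(a) The function $h_k(D)$ is either identically zero or smooth and positive. It vanishes unless $D$ is $k$-dense. It depends on the $r_k$-neighborhood of $D$. Moreover $h_k(\emptyset)=1$, $h_k(-D;-\eta)=h_k(D;\eta)$ and $N(h_k(D))\le|D|\Lambda_k$.

(b) Each $D$ of nonzero weight is divided into a {\em bare} part $(S^\circ,q^\circ)$ and {\em dressed} clusters $\gamma$, in the same way for $D$ and $-D$. Only the bare vorticity appears in the constraint on $m$ in Eq.~(\ref{rep}). A dressed cluster was created at some step $j<k$. It has mass $2^j\le|\gamma|<2^{j+1}$, a center $z_\gamma$ among its sites, and distance larger than $R_j$ from the rest of $D$. With $K_\gamma$ defined by Eq.~(\ref{Kgamma}) at step $j$, and with an absolute constant $\Delta$,
\begin{equation}
e^{-H_k}h_k(D)\le e^{-H^\circ}\prod_{e\in S^\circ}g(\eta_e)\prod_{\gamma\ {\rm dressed}}(\Delta\cdot K_\gamma) .
\label{major}
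\end{equation}
Here $H^\circ$ is obtained from $H_k$ by deleting every $W$ whose ball $X_W$ contains a bare defect.

(c) If $D$ consists of two parts at distance larger than $r_k$, then $h_k(D)$ is the product of their weights, and the division in (b) is the union of their divisions.

These properties hold at $k=0$, where every defect is bare.

\subsection{An identity for the hard-core gas}
\label{hardcore}

The isolated clusters will form a hard-core gas whose activities need not be small. We need to extract a product of local factors from its partition function, leaving a positive remainder.

Consider a finite graph of degree at most $\Delta$, with activities $K_\nu\ge0$. For a set $\Gamma$ of forbidden vertices let $\Xi(\Gamma)=\sum_I\prod_{\nu\in I}K_\nu$, where $I$ runs over the independent sets which avoid $\Gamma$. Color the graph properly with $\Delta+1$ colors and number the vertices color by color. Define recursively
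\begin{equation}
K_\nu^{t}=K_\nu\prod_{\nu'\sim\nu,\ \nu'<t}p_{\nu'},\qquad
K'_\nu=K_\nu^{\nu},\qquad p_\nu=\frac1{1+K'_\nu}.
\label{pdef}
\end{equation}
An earlier neighbor has a smaller color, so $p_\nu$ involves only activities within graph distance $\Delta$ of $\nu$. We claim that
\begin{equation}
\Xi(\Gamma)=\Big(\prod_\nu p_\nu^{-1}\Big)\sum_I\omega(I,\Gamma)\prod_{\nu\in I}K_\nu ,
\label{hc}
\end{equation}
where $I$ has the same range, $\omega(\emptyset,\emptyset)=1$, and the following properties hold.

(i) $0\le\omega(I,\Gamma)\le\Delta^{|I|}\prod_{\nu\in\Gamma}p_\nu$.

(ii) $\omega(I,\Gamma)=0$ unless every vertex of $I$ is within graph distance 3 of $\Gamma$ or of another vertex of $I$.

(iii) $\omega(I,\Gamma)$ is a sum of products of at most $C(|I|+|\Gamma|)$ factors $p_\nu$ and $K'_\nu$, with $\nu$ within distance 2 of $I\cup\Gamma$. It factorizes over parts of $I\cup\Gamma$ at distance larger than 6.

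To prove this, let $\Xi_t(\Gamma)$ be the partition function restricted to the vertices $\nu\ge t$, with activities $K_\nu^t$. Put $b=1$ if $t\in\Gamma$ and $b=0$ otherwise. Then
\begin{equation}
p_t\,\Xi_t(\Gamma)=p_t^{\,b}\,\Xi_{t+1}(\Gamma)
+\sum_{J:\ |J|+b\ge2}\big(p_t-p_t^{|J|+b}\big)\Big(\prod_{\nu\in J}K_\nu^t\Big)\,\Xi_{t+1}(\Gamma_{t,J}).
\label{elim}
\end{equation}
Here $J$ runs over the independent sets of later neighbors of $t$ which avoid $\Gamma$, and $\Gamma_{t,J}$ is $\Gamma$ together with all neighbors of $t$ and of $J$. Indeed, fix the occupied vertices after $t$, and let $J$ be those adjacent to $t$. Summing over the occupation of $t$ gives, on the left, a factor $1$ if $|J|+b=0$ and a factor $p_t$ otherwise. The first term on the right gives $p_t^{|J|+b}$, and the sum supplies the difference.

Iterating Eq.~(\ref{elim}) yields Eq.~(\ref{hc}), with $I$ the union of the selected sets $J$. A term is specified by giving, for each $\nu\in I$, the neighbor $t$ at which it was selected, so there are at most $\Delta^{|I|}$ terms. Apart from $\prod_IK_\nu$, all factors lie in $[0,1]$, and each $t\in\Gamma$ contributes at most $p_t$. This is (i). A selected vertex either has a companion in the same $J$, or is adjacent to a forbidden vertex. The latter belongs to the original $\Gamma$ or is within distance 2 of an earlier selection. This is (ii). Finally $p_t-p_t^n=K'_t\,p_t^2(1+\dots+p_t^{n-2})$, and the factor and the constraints at $t$ involve only vertices within distance 3 of $t$. This gives (iii).

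\subsection{The inductive step}

Assume the representation at level $k<k_*$. Step $k$ consists of two operations, dressing and absorption.

{\em Dressing.} Divide the lattice by a rectangular grid into cells with sides between $R_k$ and $3R_k$. Two cells {\em touch} if their distance is at most one. Otherwise their distance exceeds $R_k$. Split a $k$-dense $D$ into components by joining defects which lie in touching cells. A component is {\em light} if its mass is less than $2^{k+1}$ and none of its cells touches the cell of $x$ or of $y$. The other components form the {\em heavy} part $D_h$.

Every $r_k$-ball centered in a light component $\gamma$ carries a mass at least $2^k$, so any two such balls intersect. Thus $|\gamma|\ge2^k$ and ${\rm diam}\,\gamma\le2r_k$. Choose a site $z_\gamma=z_{-\gamma}$ of $\gamma$. The bare vorticity of $\gamma$ is a sum of closed loops on the dual lattice, and a loop of length $n$ bounds a surface of area $O(n^2)$ inside its bounding box. Hence this vorticity equals $dm_\gamma$ for an integer form $m_\gamma$ supported in $B(z_\gamma,4r_k)$, with $\sum_e|m_\gamma(e)|\le C4^k$. We take $m_{-\gamma}=-m_\gamma$, and $m_\gamma=0$ if there is no bare vorticity.

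Using $H_k$ and the ball $Q=B(z_\gamma,\rho_k)$, define
\begin{equation}
K_\gamma(\eta)=\mu_\eta(\tilde h_\gamma),\qquad
\tilde h_\gamma(\eta)=h_k(\gamma;\eta+2\pi m_\gamma)\,e^{H_k(\eta)-H_k(\eta+2\pi m_\gamma)} .
\label{Kgamma}
\end{equation}
At most $C(k+1)4^k$ terms of $H_k$ are affected by the shift. Each contributes at most $C\Lambda_k$ to $N(\tilde h_\gamma)$, so $N(\tilde h_\gamma)\le C8^k\Lambda_k$. By Eq.~(\ref{Kprop}), $K_\gamma$ depends on $X_\gamma=B(z_\gamma,2\rho_k)$ and, unless it vanishes identically,
\begin{equation}
N(K_\gamma)\le C8^k\Lambda_k,\qquad
|\partial_u\ln K_\gamma|\le C8^k\Lambda_k\Lambda_{k+1}^{-10}\|u\|_{X_\gamma}
\quad\text{for $u$ exact on $X_\gamma$}.
\label{Kgprop}
\end{equation}

In Eq.~(\ref{rep}) substitute $m\to m+\sum_\gamma m_\gamma$, the sum being over the light components. By (c), the integrand becomes $O\,e^{-H_k}h_k(D_h)\prod_\gamma\tilde h_\gamma$. The balls $B(z_\gamma,\rho_k)$ avoid $x$, $y$ and the $2r_k$-neighborhood of $D_h$, and no term of $H_k$ couples two of them. Conditional integration over $\varphi$ in these balls therefore replaces each $\tilde h_\gamma$ by $K_\gamma$, exactly.

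{\em Absorption.} The {\em footprint} of a light component is the set of cells it occupies. Consider the graph whose vertices $\nu$ are the nonempty sets of pairwise touching cells, none touching the cell of $x$ or $y$. Two vertices are adjacent if some of their cells touch. The degree is bounded by an absolute constant $\Delta$. Let $K_\nu$ be the sum of $K_\gamma$ over the light $\gamma$ with footprint $\nu$. This function is even, by the symmetry $\gamma\to-\gamma$. With $p_\nu$ given by Eq.~(\ref{pdef}), set
\begin{equation}
W_\nu=-\ln p_\nu\ge0,\qquad H_{k+1}=H_k-\sum_\nu W_\nu .
\end{equation}
Associate with $W_\nu$ a ball $X_\nu$ of radius $O(R_k)$ on which it depends, and which contains all cells touching $\nu$. These balls have bounded overlap. The recursion (\ref{pdef}) has bounded depth and involves no subtraction. Equations~(\ref{Nrules}) and (\ref{Kgprop}) therefore imply Eq.~(\ref{Wprop}) with $j=k$, so $H_{k+1}$ is a Hamiltonian of level $k+1$.

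Call a light component {\em attached} if the ball $X_\nu$ of its footprint contains a heavy defect. Fix the heavy part and the attached components. Let $\Gamma$ consist of all $\nu$ such that $X_\nu$ contains a heavy defect, together with the neighbors of the attached footprints. The sum over all remaining light components is then exactly $\Xi(\Gamma)$. Apply Eq.~(\ref{hc}) and expand each $K_\nu$, $\nu\in I$, into its terms $K_\gamma$. This gives Eq.~(\ref{rep}) at level $k+1$, with
\begin{equation}
h_{k+1}(D)=h_k(D_h)\;\omega(I,\Gamma)\prod_{\gamma\ {\rm light}}K_\gamma
\end{equation}
for $k$-dense $D$, and zero otherwise. Here $I$ is the set of footprints of the unattached light components of $D$. The heavy part keeps its division into bare and dressed defects. Each light component becomes a single dressed cluster, created at step $k$.

It remains to check (a)--(c). Locality, symmetry and factorization follow from (iii), because $r_{k+1}\ge CR_k$. Since $|I|+|\Gamma|\le C|D|$, Eqs.~(\ref{Nrules}) and (\ref{Kgprop}) give $N(h_{k+1}(D))\le C8^k\Lambda_k|D|\le\Lambda_{k+1}|D|$. All bare defects are heavy, so every $\nu$ whose ball contains one belongs to $\Gamma$. By (i) the corresponding factor $e^{W_\nu}$ is cancelled, which proves Eq.~(\ref{major}).

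For the density, let $z$ be a site of a configuration with $h_{k+1}(D)\neq0$. If $z$ lies in a light component, there is another component within distance $CR_k$, either by attachment or by (ii). If $z$ lies in a heavy component which leaves $B(z,2r_k)$, that component has a site at distance in $(2r_k,7R_k]$ from $z$. In both cases $B(z,r_{k+1})$ contains two disjoint $r_k$-balls centered on defects. It then contains $x$, or $y$, or a mass at least $2^{k+1}$. For a heavy component contained in $B(z,2r_k)$ the same conclusion holds by definition. The induction is complete.

\section{The weight of the surviving defects}
\label{weight}

Let $D$ have nonzero weight at level $k$. We treat two cases together. In the {\em local} case $k<k_*$, $D$ is a light component, $Q=B(z_D,\rho_k)$ and $m=m_D$. In the {\em global} case $k=k_*$, $Q$ is the whole lattice, and $m$ is any integer form with $dm=q^\circ$. Set
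\begin{equation}
a=2\pi(1-\Pi)m,\qquad
K(\eta)=\frac{\int_{\cal E}\big(e^{-H_k}h_k(D)\big)(\eta+a+\zeta)\,d\zeta}
{\int_{\cal E}e^{-H_k(\eta+\zeta)}\,d\zeta}.
\label{Kdef}
\end{equation}
In the local case $K=K_D$. With $c_1=\min\{c_g/4,1/20\}$, we shall prove that
\begin{equation}
\ln K(\eta)\le-c_1\beta(1+2^{-k})|D|-\tfrac1{50}\beta\|a\|^2+\beta|Y(\eta)|^2 ,
\label{Kbound}
\end{equation}
where $Y$ is a smooth {\em odd} map with at most $|D|+1$ components, and
\begin{equation}
|\partial_vY|^2\le(100-2^{-k})\|v\|^2\qquad\text{for all }v.
\label{YLip}
\end{equation}
In the local case, moreover, $Y$ has at most $|D|$ components, depends on $X_D$, and satisfies
\begin{equation}
|\partial_uY|\le\tau_k\|u\|_{X_D}\qquad\text{for $u$ exact on $X_D$}.
\label{Ysmall}
\end{equation}

We argue by induction on $k$. Let $\gamma_i$ be the dressed clusters of $D$. Denote by $j_i<k$, $z_i$, $X_i$ and $Y_i$ their steps, centers, balls and maps, and put $\tau^{(i)}=\tau_{j_i}$. By (b), the {\em buffers} $B(z_i,R_{j_i}/3)\supset X_i$ are disjoint and free of bare defects. They are contained in $Q$. In the rest of this section $\mu$, ${\cal F}$ and $M$ refer to $H^\circ$. Since $da=2\pi q^\circ$, the form $a$ is exact on the buffers and on all balls $X_W$ of $H^\circ$.

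\subsection{The thermal integration}

By Eqs.~(\ref{split}), (\ref{major}) and the inductive hypothesis, $e^{-H_k}h_k(D)\le e^{\Phi-H^\circ}$, where
\begin{equation}
\Phi=\sum_{e\in S^\circ}\Big(\frac{\beta\eta_e^2}3-c_g\beta\Big)
+\sum_i\Big(\beta|Y_i|^2-c_1\beta(1+2^{-j_i})|\gamma_i|+\ln\Delta\Big).
\end{equation}
The deleted terms $W$ are nonnegative, so the denominator in Eq.~(\ref{Kdef}) is at least $e^{-{\cal F}(\eta)}$.

We compare the two integrals by the mass-transport argument of Ref.~\cite{CE}. Let $\eta'\mapsto\eta'+w(\eta')$ be the increasing triangular (Knothe) map which sends $\mu_\eta$ to the probability measure proportional to $e^{\Phi-H^\circ}$ on $\eta+a+{\cal E}$. Thus $w-a$ takes values in ${\cal E}$. The change of variables gives
\begin{equation}
\ln K\le\mu\Big(\Phi(\eta'+w)-H^\circ(\eta'+w)+H^\circ(\eta')+\ln\det(1+\nabla w)\Big).
\end{equation}
The Jacobian is triangular with positive diagonal, so $\ln\det(1+\nabla w)\le{\rm div}_{\cal E}\,w$. Integration by parts gives $\mu({\rm div}_{\cal E}\,w)=\mu(\nabla H^\circ\cdot(w-a))$. By Eq.~(\ref{Mbound}), $H^\circ(\eta'+w)-H^\circ(\eta')\ge\nabla H^\circ\cdot w+0.49\beta\|w\|^2$. Therefore
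\begin{equation}
\ln K\le\mu\big(\Phi(\eta'+w)-0.49\beta\|w\|^2\big)-\partial_a{\cal F}(\eta).
\label{transport}
\end{equation}

Since $w$ is exact on each $X_i$, Eq.~(\ref{Ysmall}) applies to $Y_i$, and
\begin{equation}
\tfrac13(\eta'_e+w_e)^2\le2\eta_e'^2+0.4\,w_e^2,\qquad
|Y_i(\eta'+w)|^2\le(1+\tau^{(i)})|Y_i(\eta')|^2+2\tau^{(i)}\|w\|_{X_i}^2 .
\end{equation}
The bonds of $S^\circ$ and the balls $X_i$ are disjoint, and $\|w\|\ge\|a\|$. The terms containing $w$ in Eq.~(\ref{transport}) thus sum to at most $-0.09\beta\|a\|^2$.

We define $Y$ as the list of the components
\begin{equation}
\frac3\beta\,\partial_e{\cal F}\quad(e\in S^\circ),\qquad
\frac{3}{\beta\|a\|}\,\partial_a{\cal F}\quad(\text{if }a\ne0),\qquad
(1+\tau^{(i)})^{1/2}\,\mu(Y_i).
\label{Ydef}
\end{equation}
It is odd because $H^\circ$ is even, and it has the stated number of components. For $e\in S^\circ$ we have $\partial_e{\cal F}=\mu(V'(\eta'_e))$. Since $|V'(t)|\ge0.99\beta|t|$, the variance bound in Eq.~(\ref{herbst}) gives $2\beta\mu(\eta_e'^2)\le3(\partial_e{\cal F})^2/\beta+C$. The same bound shows that replacing $\mu(|Y_i|^2)$ by $|\mu(Y_i)|^2$ costs at most $4|\gamma_i|(\tau^{(i)})^2\le1$. Also
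\begin{equation}
-\partial_a{\cal F}\le\frac{\beta\|a\|^2}{36}+\frac{9(\partial_a{\cal F})^2}{\beta\|a\|^2}.
\end{equation}
Collecting the terms,
\begin{equation}
\ln K\le\beta|Y|^2-0.06\beta\|a\|^2-(c_g\beta-C)|S^\circ|
-\sum_i\Big(c_1\beta(1+2^{-j_i})|\gamma_i|-C\Big).
\end{equation}

The operator $d$ has norm at most $\sqrt{12}$, so $\|a\|^2\ge(4\pi^2/12)\sum_p(q_p^\circ)^2\ge3\sum_p|q_p^\circ|$. After setting aside $\beta\|a\|^2/50$, each unit of bare mass still gains at least $2c_1\beta$. For a dressed cluster $(2^{-j_i}-2^{-k})|\gamma_i|\ge1/2$, which pays for the constant $C$. This proves Eq.~(\ref{Kbound}).

In the local case $\partial_a{\cal F}=\mu(\partial_{2\pi m}H^\circ)$, because ${\cal F}$ is invariant under ${\cal E}$. Each of the fewer than $2^{k+1}$ components of $Y$ is then the $\mu$-average of a function which depends on $B(z_D,10r_k)$. By Eq.~(\ref{Mbound}) and the inductive hypothesis, these functions are $C4^k$-Lipschitz. Equation~(\ref{Ysmall}) follows from Eq.~(\ref{smooth}).

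\subsection{The dependence on the phase shifts}

It remains to prove Eq.~(\ref{YLip}). The Lipschitz constant must stay bounded as $k$ grows. It does so because the buffers screen the dressed clusters from the rest of the configuration.

Let $t$ be a unit vector. Call $t^\circ$ its part along the first two groups in Eq.~(\ref{Ydef}), and $t_i$ its part along $Y_i$. Put $s_j^2=\sum_{i:\,j_i=j}|t_i|^2$. We have
\begin{equation}
t\cdot Y=\mu\Big(\beta^{-1}\partial_uH^\circ+\sum_iF_i\Big),\qquad
F_i=(1+\tau^{(i)})^{1/2}\,t_i\cdot Y_i .
\end{equation}
Here $u$ is a linear combination of $a$ and of the bonds of $S^\circ$, with $\|u\|^2\le18|t^\circ|^2$. It is exact on the buffers and on all balls $X_W$ of $H^\circ$.

Let $f_i$ be the orthogonal projection of $\nabla F_i$ on the forms which are supported in $X_i$ and exact on $X_i$. Then $\Pi f_i=\Pi\nabla F_i$, and $\|f_i\|\le2\tau^{(i)}|t_i|$ by Eq.~(\ref{Ysmall}). Let $\xi$ solve Eq.~(\ref{xi}) with $f=\sum_if_i$. By Eqs.~(\ref{xibound}) and (\ref{resp2}),
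\begin{equation}
\bar n^2\equiv\sup\|\xi\|^2\le38|t^\circ|^2+9\sum_j\tau_j^2s_j^2,\qquad
\nabla(t\cdot Y)=\Psi_1+\Psi_2,
\end{equation}
where $\Psi_1=\mu((1+M)\xi)$ and $\Psi_2=\sum_i\mu(\nabla F_i)$. We have $\|\Psi_1\|\le1.02\,\bar n$. Let $X^{j}$ be the union of the $X_i$ with $j_i=j$. The form $\Psi_2$ is supported in the union of these disjoint sets, and by induction
\begin{equation}
\|\Psi_2\|^2_{X^j}\le(1+\tau_j)(100-2^{-j})s_j^2 .
\end{equation}

To bound $\Psi_1$ on $X^j$, write $M=M'+M''$, where $M''$ comes from the families ${\cal W}_{j'}$ with $j'\ge j$. Then $\|M''\xi\|\le\Lambda_{j+1}^{-3}\bar n$, while $M'$ has range at most $r_j$. Apply Eq.~(\ref{decay}) in each buffer with $j_i=j$, taking $p=2$, $r=4\rho_j$ and $R=R_j/3$. For $s$ we take $2\tau_j|t_i|$ plus the $L^2(\mu)$ norm of $M''\xi$ on that buffer. This bounds $\xi$ on $B(z_i,4\rho_j)$, and hence $(1+M)\xi$ on $X_i$. The buffers are disjoint, so summing the squares gives
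\begin{equation}
\|\Psi_1\|_{X^j}\le C\big(\Lambda_{j+1}^{-3}\,\bar n+\tau_js_j\big).
\end{equation}
It follows that $2\Psi_1\cdot\Psi_2\le\bar n^2+C\sum_j\Lambda_{j+1}^{-3}s_j^2$, and therefore
\begin{equation}
\|\nabla(t\cdot Y)\|^2\le80|t^\circ|^2+\sum_{j<k}\big(100-2^{-j}+C\Lambda_{j+1}^{-3}\big)s_j^2
\le100-2^{-k}.
\end{equation}
In the last step we used $C\Lambda_{j+1}^{-3}\le2^{-j-1}$. This proves Eq.~(\ref{YLip}) and closes the induction.

\section{The ferromagnetic phase}
\label{ferro}

We now use Eq.~(\ref{rep}) at $k=k_*$. From here on $\mu$ is the measure of $H_{k_*}$ on the whole lattice, with base point $-A$. It is the normalized term $D=\emptyset$, $m=0$. Let ${\cal R}(A)$ be the sum of the ratios $K(-A)$ of Eq.~(\ref{Kdef}) over all other pairs $(D,m)$. All weights are nonnegative, so for $|O|\le1$
\begin{equation}
|\langle O\rangle-\mu(O)|\le2\min(1,{\cal R}).
\label{compare}
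\end{equation}
We first show that the disorder average of the right-hand side is small, and then compute $\mu(O)$.

\subsection{The average over the phase shifts}

Equation~(\ref{law}) implies that every odd $\ell$-Lipschitz function $F$ of the shifts satisfies
\begin{equation}
[e^{F}]\le e^{C_0\sigma\ell^2},
\label{conc}
\end{equation}
with an absolute constant $C_0$.

To see this, let $\bar P(t)=\int_t^\infty P$. For $t,h\ge0$ we have $\bar P(t)\le2\sqrt\sigma P(t)$ and $\bar P(t+h)\le\bar P(t)e^{-h^2/(5\sigma)}$. The odd increasing map ${\cal T}$, defined by $\bar P({\cal T}(z))=e^{-z}/2$ for $z\ge0$, sends the two-sided exponential law to $P$. The two inequalities give
\begin{equation}
|{\cal T}(z)-{\cal T}(z')|^2\le10\,\sigma\min\{|z-z'|^2,|z-z'|\}.
\end{equation}
Maurey's inequality~\cite{Mau} states that, for independent two-sided exponential variables, $\mathbb E\,e^{\hat F}\;\mathbb E\,e^{-F}\le1$. Here
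\begin{equation}
\hat F(z)=\inf_{z'}\Big\{F(z')+\kappa\sum_e\min\big(|z_e-z_e'|^2,|z_e-z_e'|\big)\Big\},
\end{equation}
and $\kappa>0$ is absolute. For the function $F\circ{\cal T}$ the infimum is at least $F\circ{\cal T}-10\sigma\ell^2/(4\kappa)$. Since $F$ is odd, $[e^F]=[e^{-F}]$, and Eq.~(\ref{conc}) follows.

Apply Eq.~(\ref{conc}) to $t\cdot Y$ and average over a Gaussian vector $t$ with variance $2\lambda$ per component. For an odd $10$-Lipschitz map $Y$ with $n$ components this gives
\begin{equation}
[e^{\lambda|Y|^2}]\le(1-400C_0\sigma\lambda)^{-n/2}\le2^{n/2},\qquad
\lambda\equiv\min\Big\{\beta,\frac1{800C_0\sigma}\Big\}.
\end{equation}
Since $\lambda/\beta\le1$, we have $\min(1,{\cal R})\le\sum K^{\lambda/\beta}$. Equation~(\ref{Kbound}) then yields
\begin{equation}
[\min(1,{\cal R})]\le\sum_{(D,m)\ne(\emptyset,0)}2^{|D|+1}\,e^{-c_1\lambda|D|-\lambda\|a\|^2/50},
\label{frac}
\end{equation}
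where $D$ is $k_*$-dense.

\subsection{The entropy of the dense configurations}

There are at most $\beta^{Cn}$ configurations of mass $n\ge1$ which are $k_*$-dense, uniformly in $L$.

To prove this, let ${\cal N}_0$ be the set of sites carrying a defect. For $1\le j\le k_*$ let ${\cal N}_j$ be a maximal subset of ${\cal N}_{j-1}$ whose points are farther than $2r_j$ from each other and from $x,y$. Put ${\cal N}_{k_*+1}=\emptyset$. Density gives $|{\cal N}_j|\le2^{-j}n$. By maximality, and by $L<10r_{k_*+1}$ at the last step, ${\cal N}_{j-1}$ lies within distance $10r_j$ of ${\cal N}_j\cup\{x,y\}$.

Let $t=2^{1-j}n$. If $t<1$, then ${\cal N}_{j-1}$ is empty. Otherwise, given ${\cal N}_j$, it consists of at most $t$ sites chosen among at most $Ctr_j^3$, which leaves at most $(Cr_j^3)^t$ possibilities. The logarithm of the number of sets ${\cal N}_0$ is therefore at most
\begin{equation}
n\sum_{j\ge1}2^{1-j}\ln(Cr_j^3)\le Cn\ln\beta .
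\end{equation}
Given ${\cal N}_0$ there are at most $C^n$ configurations of mass $n$, which proves the claim.

For fixed $D$, the classes $m$ are labeled by winding numbers $l\in\mathbb Z^3$. The constant part of $a$ has squared norm $4\pi^2L|l+l_0|^2$, where $l_0\in\mathbb R^3$ depends on $D$ and vanishes for $D=\emptyset$. For $\lambda\ge1$, the sum of $e^{-\lambda\|a\|^2/50}$ over $m$ is thus at most $C$. For $D=\emptyset$ and $m\ne0$ it is at most $Ce^{-c\lambda}$. Equation~(\ref{frac}) becomes
\begin{equation}
[\min(1,{\cal R})]\le Ce^{-c\lambda}+C\sum_{n\ge1}\big(2\beta^Ce^{-c_1\lambda}\big)^n\le T^2 .
\label{Rsmall}
\end{equation}
The last inequality holds once $\lambda/\ln\beta$ exceeds a constant depending on $\varepsilon$. This is guaranteed by Eq.~(\ref{region}) for small $T_0$ and $c_0$. The logarithm in Eq.~(\ref{region}) is needed only here.

\subsection{The magnetic and overlap correlations}

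Let $\iota\in{\cal E}$ be the unit electric current between $x$ and $y$, defined by $\iota\cdot d\psi=\psi_y-\psi_x$ for all $\psi$. Then $\|\iota\|^2=\Omega_{xy}=O(1)$. Under $\mu$ the phase difference is $\Theta=\varphi_y-\varphi_x=\iota\cdot(\eta+A)$.

In Eq.~(\ref{HS}) with $F=F'=\Theta$ we have $\zeta=\iota-{\cal S}\Pi M\zeta$. Hence, for every realization of the disorder,
\begin{equation}
{\rm Var}_\mu\Theta=T\,\Omega_{xy}+O(\varepsilon T).
\end{equation}
The mean is $\mu(\Theta)=\iota\cdot A+\mu(\iota\cdot\eta)$, and the second term is odd in $A$. By Eqs.~(\ref{xi}) and (\ref{resp1}), its derivative with respect to the base point in a direction $u$ is $-\mu(\iota\cdot{\cal S}\Pi M\xi)=O(\varepsilon\|u\|)$, because $\iota$ is orthogonal to $(1-\Pi)u$. By Eq.~(\ref{conc}) its mean square is $O(\varepsilon^2\sigma)$. Thus
\begin{equation}
[\mu(\Theta)^2]=[A^2]\,\Omega_{xy}+O(\varepsilon\sigma).
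\end{equation}
Equations~(\ref{herbst}) and (\ref{conc}) also show that the fourth central moment of $\Theta$ under $\mu$ is $O(T^2)$, and that $[\mu(\Theta)^4]=O(\sigma^2)$. Expanding the cosine, with $\Theta'$ an independent copy of $\Theta$, we find
\begin{align}
[\mu(\cos\Theta)]&=1-\tfrac12\big(T+[A^2]\big)\Omega_{xy}+O\big(\varepsilon(T+\sigma)+(T+\sigma)^2\big),\\
|\mu(e^{i\Theta})|^2&=(\mu\otimes\mu)\big(\cos(\Theta-\Theta')\big)=1-T\,\Omega_{xy}+O(\varepsilon T+T^2).
\end{align}
The function $G$ is real because $P$ is even. By Eqs.~(\ref{compare}) and (\ref{Rsmall}), $G$ and $G_o$ differ by $O(T^2)$ from the first expression and from the disorder average of the second. Choosing $\varepsilon$ small in terms of $\epsilon$, and then $T_0$ and $c_0$ small, we obtain Eqs.~(\ref{mainG}) and (\ref{mainGo}). This proves the theorem.

We close by comparing with earlier results. For the cosine distribution on the N line, Eqs.~(\ref{mainG}) and (\ref{mainGo}) both give $1-T\,\Omega_{xy}+o(T)$. This agrees with the exact identity $G=G_o$~\cite{ON}, which we have not used. At large distance $1-G=2g_0T+o(T)$. For periodic boundary conditions, this proves the linear behavior conjectured in Ref.~\cite{GS} and identifies its coefficient. For $\sigma\to0$ we recover the first spin-wave correction of the pure model~\cite{BFLLS}. Finally, the theorem limits the reentrance observed in Ref.~\cite{AV}: at low temperature, ferromagnetism persists at least up to $\sigma=c_0/\ln(1/T)$. The simulations indicate that the critical disorder stays positive as $T\to0$, and a proof of this remains open.

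\end{document}
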